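\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm}

\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[prop]{Definition}
\numberwithin{equation}{section}

\def\co{\colon\thinspace}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\rmd}{\mathrm{d}}
\newcommand{\rme}{\mathrm{e}}
\newcommand{\eps}{\varepsilon}
\newcommand{\calM}{\mathcal{M}}
\newcommand{\htop}{h_{\mathrm{top}}}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\Int}{Int}
\DeclareMathOperator{\rot}{rot}
\DeclareMathOperator{\vol}{vol}

\begin{document}

\title[Zero entropy and Bott integrability]{Contact forms of zero entropy
are limits of Bott-integrable ones}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove that on a closed $3$-manifold every contact form whose Reeb flow has
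zero topological entropy is a $C^0$-limit of Bott-integrable contact forms
defining the same contact structure. No non-degeneracy is assumed. For Reeb
flows, and with respect to uniform convergence of energy surfaces, this answers
Katok's question whether low-dimensional conservative systems of zero entropy
are limits of integrable ones. We also show that a Reeb flow of zero entropy has
a non-constant continuous first integral, unless it has exactly two periodic
orbits.
\end{abstract}

\maketitle

\section{Introduction}
`In low dimensions is every conservative dynamical system with zero topological
entropy a limit of integrable systems?' In this question of Katok~\cite{katok},
which we quote from~\cite{bram}, low dimensions means maps of surfaces and flows
on $3$-manifolds. Here we give an answer for Reeb flows. Earlier work is
surveyed in Section~\ref{subsection:literature}.

\subsection{Integrability and entropy}
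Throughout, $M$ is a closed, connected, oriented $3$-manifold, and $\alpha$ is
a smooth positive contact form on~$M$, with contact structure $\xi=\ker\alpha$
and Reeb vector field $R=R_\alpha$. We write $\htop(\alpha)$ for the topological
entropy of the Reeb flow. The following notion is due to Geiges, Hedicke and
Sa\u{g}lam~\cite{ghs}.

\begin{defn}
The form $\alpha$ is \textbf{Bott integrable} if $\rmd f(R)=0$ for some
Morse--Bott function $f\co M\to\R$ whose critical submanifolds have positive
codimension.
\end{defn}

Such forms have zero entropy, by a theorem of Paternain~\cite{pate}. The
converse is false: there are ergodic Reeb flows with only two periodic orbits
\cite{kato73,agz}, and these have zero entropy but no non-constant continuous
integral. So the best one can hope for is an approximation.

The form $\rme^u\alpha$ is the one induced on the graph of $u$ in the
symplectisation of $(M,\alpha)$. Hence $C^0$-convergence of contact forms
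for~$\xi$ means uniform convergence of energy surfaces. This is the contact
counterpart of convergence in Hofer's metric.

\subsection{The main results}
Our principal result says that in this topology entropy is the only obstruction
to integrable approximation.

\begin{thm}
\label{thm:main}
If $\htop(\alpha)=0$, then for every $\eps>0$ there is a smooth function
$u\co M\to(-\eps,\eps)$ such that $\rme^u\alpha$ is Bott integrable.
\end{thm}

Nothing is assumed about $M$, about $\xi$, or about the periodic orbits. Even
the existence of a single Bott-integrable form for $\xi$ is part of the
conclusion.

The proof, which is completed in Section~\ref{section:existence}, revolves
around what we call a calibration. This is a closed $1$-form $\eta$ on the
complement of finitely many periodic orbits that winds positively around them
and has $\eta(R)$ uniformly close to~$1$. In Section~\ref{section:model} we turn
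a calibration into an integrable approximation. Calibrations are found by
duality: their absence is witnessed by a pair of invariant measures. In
Section~\ref{section:inflation} we deform $\alpha$ along such measures and apply
the Weyl law of embedded contact homology. This requires some homological
information, which Section~\ref{section:surface} extracts from the vanishing of
the entropy.

The arguments of Section~\ref{section:surface} also show that, apart from
examples like those above, the flow of $\alpha$ itself has an integral.

\begin{thm}
\label{thm:integral}
If $\htop(\alpha)=0$, then the Reeb flow has exactly two periodic orbits, or it
preserves a non-constant continuous function $M\to\R$.
\end{thm}

This is proved in Section~\ref{subsection:integral}. Every closed Riemannian
surface has at least two closed geodesics, and each of them gives two periodic
orbits. So we have the following consequence.

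\begin{cor}
\label{cor:transitive}
A Reeb flow on $M$ with a dense orbit and more than two periodic orbits has
positive topological entropy. In particular, this holds for every geodesic flow
with a dense orbit on the unit tangent bundle of a closed Riemannian surface.\qed
\end{cor}

\subsection{The scope of the approximation theorem}
Theorem~\ref{thm:main} is not an instance of some general $C^0$-flexibility. A
$C^\infty$-generic contact form has positive entropy~\cite{cdhr} and is a point
of lower semicontinuity of $\htop$ for the $C^0$-topology~\cite{admp}. Such a
form is not a limit of Bott-integrable ones. We do not prove this converse for
every form of positive entropy. Nor do we control the derivatives of~$u$, so no
claim is made that the approximating flows converge as maps.

\subsection{The literature on zero entropy}
\label{subsection:literature}
Bramham~\cite{bram} showed that irrational pseudo-rotations of the disc are
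$C^0$-limits of periodic maps; see also~\cite{leca,brzh}. Brandenbursky and
Khanevsky \cite{brkh,khan} showed that `integrable' cannot be replaced by
`autonomous' in Katok's question, either for the $C^0$-topology or for Hofer's
metric. Surface maps of zero entropy in genus zero have been analysed by Franks
and Handel~\cite{frha} and by Le Calvez and Tal~\cite{lcta}.
Theorem~\ref{thm:integral} rests on this theory. For geodesic flows on the torus,
and on the sphere under an additional hypothesis, Corollary~\ref{cor:transitive}
can be found in the work of Schr\"oder~\cite{schr}.

For Reeb flows, the closest result is that of Colin, Dehornoy and
Rechtman~\cite{cdr}: a \emph{non-degenerate} Reeb flow of zero entropy is carried
by a rational open book, and $M$ is then a graph manifold. The papers
\cite{ghs,ghs2} study which manifolds and contact structures admit a
Bott-integrable form.

Several ideas are borrowed from elsewhere. The duality between closed forms and
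invariant measures goes back to Schwartzman, Sullivan~\cite{sull} and
Fried~\cite{frie}. It was used in~\cite{cdhr} to find surfaces of section for
generic Reeb flows. The link between action, linking numbers and the Weyl law
appears in \cite{hutc,bhs}, and we differentiate spectral invariants as
Irie does~\cite{irie}. The angle functions in Lemma~\ref{lem:primitive} are those
of Gambaudo and Ghys~\cite{gagh}. Lemma~\ref{lem:deform} is a quantitative form
of Giroux's proof~\cite{giro} that an open book supports only one contact
structure. The integrable model is assembled from blocks like those
of~\cite{ghs}.

\section{Calibrations}
\label{section:calibrations}
In this section we fix notation and introduce calibrations.

\subsection{Conventions}
Set $\Omega:=\alpha\wedge\rmd\alpha$. For a $1$-form $\lambda$ define the vector
field $\curl\lambda$ by $i_{\curl\lambda}\Omega=\rmd\lambda$. Thus
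$\curl\alpha=R$. The form $\lambda$ is a positive contact form if and only if
$\lambda(\curl\lambda)>0$, and then
$R_\lambda=\curl\lambda/\lambda(\curl\lambda)$. For a path $\lambda_s$ of contact
forms, Gray stability \cite[Section~2.2]{geig} gives an isotopy $\Psi_s$ with
\begin{equation}
\label{eqn:gray}
\Psi_s^*\lambda_s=\rme^{u_s}\lambda_0,\qquad u_0=0,\qquad
\dot u_s=\dot\lambda_s(R_{\lambda_s})\circ\Psi_s.
\end{equation}

Invariant measures are finite and non-negative unless they are called signed.
The class $[\mu]\in H_1(M;\R)$ of an invariant measure is defined by
$\kappa\mapsto\int\kappa(R)\,\rmd\mu$ for closed $1$-forms~$\kappa$. We write
$\calM$ for the compact convex set of invariant probability measures.

Periodic orbits $\gamma$ are embedded, and $T_\gamma$ denotes the period. A
\textbf{Reeb cycle} is a finite real combination $a=\sum w_\gamma\gamma$ of
periodic orbits. Integration with respect to time makes it a signed invariant
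measure of total variation $|a|=\sum|w_\gamma|T_\gamma$. It is an
\textbf{orbit set} if the $w_\gamma$ are positive integers.

\subsection{Polar forms}
Fix a Riemannian metric for which $R$ is a unit normal to~$\xi$. The exponential
map and a positive orthonormal frame of $\xi|_\gamma$ give cylindrical
coordinates $(\tau,r,\theta)$ around a periodic orbit~$\gamma$, with
$\tau\in\R/T_\gamma\Z$. Since periods are bounded below, we can take frames whose
covariant derivatives are bounded independently of~$\gamma$.

Let $L$ be a finite union of periodic orbits. Let $M_L$ be the compact manifold
obtained by replacing each component of $L$ by the torus $\{r=0\}$. The vector
field $R$ extends smoothly to~$M_L$. On a boundary torus it equals
$\partial_\tau+q(\tau,\theta)\partial_\theta$, with $q$ bounded independently
of~$\gamma$. By the theory of the rotation number, $q$ has the same mean
$\overline q$ for all invariant probability measures on this torus. We set
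\[ \vartheta^0_\gamma:=(\rmd\theta-\overline q\,\rmd\tau)/2\pi. \]

Forms on the boundary torus will be extended independently of~$r$. If
$\vartheta$ is a closed $1$-form on it with $\vartheta(\partial_\theta)>0$, put
$W_\vartheta:=\partial_\tau-
\bigl(\vartheta(\partial_\tau)/\vartheta(\partial_\theta)\bigr)\partial_\theta$.
Then $\vartheta(W_\vartheta)=0$, and $|W_\vartheta-R|=O(r)$ in~$M$. For a
non-decreasing function $\chi(r)$ that vanishes near~$0$ we have
\begin{equation}
\label{eqn:cap}
\curl(\chi\vartheta)=\rho W_\vartheta,\qquad\text{where}\quad
\rho\,\Omega=\rmd\tau\wedge\rmd\chi\wedge\vartheta\geq0.
\end{equation}

A \textbf{polar form} is a smooth closed $1$-form $\eta$ on some~$M_L$, where $L$
may be empty. Its \textbf{weight} $w_\gamma$ at $\gamma\subset L$ is its integral
over the $\theta$-circle, and its \textbf{residue} is the Reeb cycle
$\sum w_\gamma\gamma$. By the cohomology sequence of $(M,M\setminus L)$, the
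residues are precisely the Reeb cycles that vanish in $H_1(M;\R)$. We may enlarge
$L$ by orbits of weight zero, so polar forms can be added.

Every invariant measure $\mu$ lifts to an invariant measure $\tilde\mu$
on~$M_L$. The number
\[ \langle\eta,\mu\rangle:=\int_{M_L}\eta(R)\,\rmd\tilde\mu \]
does not depend on the lift, because $\overline q$ does not. It is bilinear and
depends only on the cohomology class of~$\eta$. It is continuous in
$\mu\in\calM$, since $\calM$ is a quotient of the compact space of invariant
probability measures on~$M_L$.

\begin{defn}
An \textbf{$\eps$-calibration} of $\alpha$ is a polar form $\eta$ with
$|\eta(R)-1|<\eps$ on $M_L$ and $\eta(\partial_\theta)>0$ on $\partial M_L$.
\end{defn}

\begin{lem}
\label{lem:average}
Suppose that $\langle\eta,\mu\rangle$ lies in an open interval $I$ for all
$\mu\in\calM$. Then $\eta$ is cohomologous to a form $\eta'$ with $\eta'(R)\in I$
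everywhere. If all weights are positive, one can achieve
$\eta'(\partial_\theta)>0$ on $\partial M_L$.
\end{lem}

\begin{proof}
We may assume that $\eta$ has constant coefficients on the boundary tori. With
$\phi_t$ the Reeb flow, set $\eta':=\frac1T\int_0^T\phi_t^*\eta\,\rmd t$. Then
$\eta'(R)$ is the time average of $\eta(R)$. Limits of averages over long orbit
segments are invariant measures, so $\eta'(R)\in I$ for large~$T$. The last
assertion holds because the boundary flow permutes the oriented $\theta$-circles.
\end{proof}

In the same way, $\vartheta^0_\gamma$ is cohomologous to forms $\vartheta$ with
$\vartheta(\partial_\theta)>0$ and with $|\vartheta(R)|$ as small as we like near
$r=0$.

\subsection{Surfaces of section}
\label{subsection:section}
Let $\eta$ be a polar form with $\eta(R)>0$. After a small perturbation its class
is rational. Then $\eta$ is a positive multiple of $\rmd p$, where
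$p\co M_L\to\R/\Z$ is a fibration with compact, connected fibre~$S$. The flow
defines a return map $\psi\co S\to S$. On $\Int S$ the form $\rmd\alpha$ is an
area form of finite area, and $\psi^*\alpha-\alpha$ is the differential of the
return time.

If $\htop(\alpha)=0$, then $\psi$ has zero entropy. This follows from the
variational principle and Abramov's formula, since measures on $\partial S$ have
no entropy. In particular, the Nielsen--Thurston form of $\psi$ then has no
pseudo-Anosov component~\cite{flp}.

\section{From calibrations to integrable forms}
\label{section:model}
The aim of this section is the following statement.

\begin{prop}
\label{prop:model}
Suppose that $\htop(\alpha)=0$ and that $\alpha$ has an $\eps$-calibration with
$\eps<1/4$. Then $\rme^u\alpha$ is Bott integrable for some smooth $u$ with
$|u|<2\eps$.
\end{prop}

\subsection{Capping off the calibration}
Being a calibration is an open condition, so we may assume that $\eta$ is
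rational. On a collar of a boundary torus, $\eta$ differs from the
$r$-independent extension of its boundary values by $\rmd F$, with $F=0$ at
$r=0$. The functions $F$, $\rmd F(R)$ and $\rmd r(R)$ are $O(r)$. Cutting off $F$
at scale $r_0$ therefore changes $\eta(R)$ by $O(r_0)$. So we may assume that
$\eta=\rmd\tau+\vartheta$ near each component of~$L$, with $\vartheta$ independent
of~$r$, $\vartheta(\partial_\theta)>0$, and $|\vartheta(R)|<\eps$ at $r=0$.

Let $V$ be the union of thin solid tori $\{r\leq r_1\}$ around~$L$. Let $\chi(r)$
be non-decreasing, equal to $0$ near $0$ and to $1$ near~$r_1$. Define a smooth
$1$-form $\beta$ on $M$ by $\beta=\rmd\tau+\chi\vartheta$ on~$V$ and $\beta=\eta$
elsewhere. By~\eqref{eqn:cap} we have $\curl\beta=\rho W$, where $\rho\geq0$ is
supported in~$V$ and $W=W_\vartheta$. For $r_1$ small,
\begin{equation}
\label{eqn:beta}
|\beta(R)-1|<\eps,\qquad \beta(W)=1,\qquad |\alpha(W)-1|<\eps.
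\end{equation}

Write $\vartheta=c\,\rmd(\theta+k(\tau,\theta))+c'\,\rmd\tau$ with constants
$c>0$ and~$c'$, so that $1+\partial_\theta k>0$. Let $\chi_1(r)\in[0,1]$ vanish
near~$0$ and equal $1$ on the support of~$\chi$. With $\theta+\chi_1k$ as new
angular coordinate, $\beta$ is invariant under the rotation action of $T^2$ on a
neighbourhood of~$V$.

\subsection{The deformation lemma}
The next lemma allows us to replace $\rmd\alpha$ by any exact $2$-form that is
positive on $\ker\beta$, at a cost that depends only on~$\eps$.

\begin{lem}
\label{lem:deform}
Let $\sigma$ be a $1$-form on $M$ with $\beta\wedge\rmd\sigma>0$. For small
$\delta>0$, the form $(1-\delta)\beta+\delta\sigma$ is a contact form
diffeomorphic to $\rme^u\alpha$ for some $u$ with $|u|<2\eps$.
\end{lem}

\begin{proof}
First consider $\lambda_s=(1-s)\beta+s\alpha$ for $s\in[\delta,1]$. Its curl is
$X=sR+(1-s)\rho W$. With $J:=s+(1-s)\rho$, we get from~\eqref{eqn:beta} that
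\[ \lambda_s(X)\geq(1-\eps)J>0\qquad\text{and}\qquad
|\dot\lambda_s(X)|\leq\eps J. \]
So the $\lambda_s$ are contact forms with
$|\dot\lambda_s(R_{\lambda_s})|\leq\eps/(1-\eps)$.

Next set $\sigma_s=(1-s)\alpha+s\sigma$ and
$\lambda'_s=(1-\delta)\beta+\delta\sigma_s$ for $s\in[0,1]$. Then
\[ \curl\lambda'_s=(1-\delta)\rho W+\delta\curl\sigma_s. \]
The vector fields $W$ and $\curl\sigma_s$ are bounded. For small $\delta$ the
values of $\lambda'_s$ on both have a positive lower bound independent of $s$
and~$\delta$. So the $\lambda'_s$ are contact forms with uniformly bounded Reeb
vector fields. As $\dot\lambda'_s=\delta(\sigma-\alpha)$, formula
\eqref{eqn:gray} applied to the two paths gives
$|u|\leq\eps/(1-\eps)+O(\delta)<2\eps$.
\end{proof}

\subsection{The integrable model}
It remains to make a good choice of~$\sigma$.

\begin{proof}[Proof of Proposition~\ref{prop:model}]
The fibration $p$ restricts to a fibration of $M\setminus\Int V$, whose monodromy
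has no pseudo-Anosov component. Suspend the boundary of an invariant tubular
neighbourhood of the reducing curves. This gives disjoint tori, transverse to the
fibres, that cut $M\setminus\Int V$ into bundles with monodromy isotopic to a
periodic map.

Thicken these tori to copies of $[-1,1]\times T^2$ on which $\eta$ is a constant
$1$-form on the $T^2$-factor. We call these copies and the components of $V$ the
\emph{toric blocks}, and we write $r$ for the coordinate transverse to their
tori. Near each block, $\beta$ is $T^2$-invariant.

Each of the remaining connected pieces $N_j$ carries a vector field $Y_j$ with
periodic flow and $\rmd p(Y_j)=1$. Periodic orientation-preserving circle
diffeomorphisms are conjugate to rotations, and $\mathrm{Diff}^+(S^1)$
deformation retracts to the rotation group. After a fibre-preserving isotopy near
$\partial N_j$, we may therefore assume that $Y_j$ generates a subgroup of the
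$T^2$-action there.

Near the toric blocks, let $\sigma$ be the $T^2$-average of~$\alpha$. Since
$\beta\wedge\rmd\alpha>0$ and $\beta$ is invariant, we have
$\beta\wedge\rmd\sigma>0$. Near $\partial N_j$, where $\beta=\eta$, adding
$k_0(r)\,\rmd r+k_1(r)\eta$ to $\sigma$ does not affect $\beta\wedge\rmd\sigma$.
We use this to arrange $\sigma(\partial_r)=\sigma(Y_j)=0$ near $\partial N_j$.
None of these operations changes the integral of $\sigma\wedge\eta$ over a
boundary torus of~$N_j$, so
\[ \int_{\partial N_j}\sigma\wedge\eta=\int_{\partial N_j}\alpha\wedge\eta
=\int_{N_j}\rmd\alpha\wedge\eta>0. \]

Let $S_j$ be a fibre of~$N_j$. Its components are permuted transitively by the
return map of~$Y_j$. Hence $\sigma$ has positive integral over the boundary of
each component. By \cite[Lemma~3.3]{ghs}, it extends from a collar of
$\partial S_j$ to a primitive of a positive area form on~$S_j$. Average this
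primitive over the finite group generated by the return map, and extend it to a
$Y_j$-invariant form on $N_j$ with $\sigma(Y_j)=0$. We now have a global form
$\sigma$ with $\beta\wedge\rmd\sigma>0$, and $i_{Y_j}\rmd\sigma=0$ on~$N_j$.

The Reeb vector field of $(1-\delta)\beta+\delta\sigma$ is parallel to $Y_j$
on~$N_j$. On the toric blocks it preserves~$r$, since there the contact form is
$T^2$-invariant. On the orbifold $N_j/S^1$ choose a Morse function that has
rotationally symmetric extrema at the cone points and is a regular function of
$r$ near the boundary. Lift it to~$N_j$. Extend over the toric blocks by Morse
functions of~$r$ that equal $r^2$, up to a constant, near~$L$. The result is an
invariant Morse--Bott function, and Lemma~\ref{lem:deform} finishes the proof.
\end{proof}

\section{Deforming along invariant measures}
\label{section:inflation}
In this section the entropy plays no role. Fix a class $\Gamma\in H_1(M;\Z)$ for
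which $c_1(\xi)+2\mathrm{PD}(\Gamma)$ is torsion. We are going to prove the
following.

\begin{prop}
\label{prop:inflate}
Let $\mu_0,\mu_1$ be invariant measures with $[\mu_0]=[\mu_1]=0$ and
$\mu_1(M)>\mu_0(M)$. Let $a_*$ be a Reeb cycle with $[a_*]=-\Gamma$ in
$H_1(M;\R)$. Then there are an orbit set $a$ and a polar form $\eta$ with residue
$a+a_*$ such that $\langle\eta,\mu_1-\mu_0\rangle>0$.
\end{prop}

The idea is easiest to see when $\mu_j=\rho_j\Omega$ with $\rho_j$ smooth. Then
$\rho_jR=\curl\beta_j$ for some~$\beta_j$, and $\alpha+t\beta_j$ has the same
orbits as~$\alpha$. Its volume has $t$-derivative $2\mu_j(M)$ at $t=0$, and its
periods change by linking numbers with~$\mu_j$. The Weyl law compares these two
effects. For general measures we have to smooth~$\beta_j$, and the main task is
to make the Weyl law uniform in the smoothing parameter.

\subsection{Spectral invariants}
A sequence of non-zero homogeneous classes in $\mathrm{ECH}(M,\xi,\Gamma)$, with
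degrees tending to infinity, assigns numbers $c_k(\lambda)$ to every contact form
$\lambda$ for~$\xi$. They have the following properties \cite{chr,irie}.
\begin{itemize}
\item[(S1)] $c_k(\lambda)=\int_a\lambda$ for an orbit set $a$ of $\lambda$ in the
class~$\Gamma$.
\item[(S2)] $\rme^{\min u}c_k(\lambda)\leq c_k(\rme^u\lambda)\leq
\rme^{\max u}c_k(\lambda)$.
\item[(S3)] $c_k(\alpha)\to\infty$ and
$c_k(\lambda)^2/c_k(\alpha)^2\to\vol(\lambda)/\vol(\alpha)$, where
$\vol(\lambda)=\int\lambda\wedge\rmd\lambda$.
\end{itemize}

If the segment from $\alpha$ to a $1$-form $\lambda$ consists of contact forms,
we define $c_k(\lambda)$ by pulling $\lambda$ back with the Gray isotopy. A
homotopic path of contact forms gives the same value, since $c_k$ is continuous
and the actions of orbit sets of $\lambda$ form a null set. We need the following
mean value property.
\begin{itemize}
\item[(S4)] Suppose that the triangle with vertices $\alpha,\lambda_0,\lambda_1$
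consists of contact forms. Then some $\lambda_s=(1-s)\lambda_0+s\lambda_1$,
$s\in[0,1]$, has an orbit set $a$ in the class $\Gamma$ with
\[ \int_a\lambda_s=c_k(\lambda_s)\qquad\text{and}\qquad
\int_a(\lambda_1-\lambda_0)\geq c_k(\lambda_1)-c_k(\lambda_0). \]
\end{itemize}
To see this, use the Gray isotopy to pass to a path of forms for~$\xi$. This does
not change the integral of $\dot\lambda_s$ over periodic orbits. As shown
in~\cite{irie}, after a $C^\infty$-small perturbation almost every form on the
path is non-degenerate, and the Lipschitz function $s\mapsto c_k(\lambda_s)$ has
derivative $\int_a\dot\lambda_s$ for almost every~$s$, with $a$ as in~(S1). At
some such $s$ the derivative is at least the total increment. Now let the
perturbation tend to zero and apply the Arzel\`a--Ascoli theorem.

\subsection{Primitives of invariant measures}
An invariant measure $\nu$ defines a closed $2$-form $\omega_\nu$ with measure
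coefficients by $\int\kappa\wedge\omega_\nu=\int\kappa(R)\,\rmd\nu$. The periodic
orbits of positive mass will be called the \textbf{atoms} of~$\nu$.

A \textbf{flow box} is a positively embedded product $I\times D$ of a closed
interval and a closed round disc in~$\mathbb{C}$, with coordinates $(\tau,z)$ and
$R=\partial_\tau$. There $\nu=\rmd\tau\otimes m$, and point masses of $m$
correspond to atoms of~$\nu$. The form
\[ b:=\int_Db_w\,\rmd m(w),\qquad b_w:=\frac1{2\pi}\,\rmd\arg(z-w), \]
has integrable coefficients and satisfies $\rmd b=\omega_\nu$ and $b(R)=0$.

For a $1$-form $\zeta$ with measure coefficients, we define the upper
semicontinuous function
\[ \Lambda(\zeta,x):=\limsup_{y\to x,\ \delta\to0}\
\delta^{-2}\,|\zeta|\bigl(B_\delta(y)\bigr). \]
It vanishes for bounded forms. The integral of $|b_w|$ over a $\delta$-disc
around $z$ is at most a constant times $\delta^2/(\delta+|z-w|)$. By dominated
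convergence, $\Lambda(b,(\tau,z))$ is at most a constant times $m(\{z\})$.

Call a locally bounded function $F$ \textbf{tame} if it is $C^1$ along flow
lines, $\rmd F$ is locally integrable, and at every point $x$ outside the atoms
both $F$ and $\rmd F(R)$ are continuous and $\Lambda(\rmd F,x)=0$.

For the rest of this section, $C$ and the constants in $O(\,\cdot\,)$ depend only
on $(M,\alpha)$ and on auxiliary choices made once and for all.

\begin{lem}
\label{lem:primitive}
Let $\nu$ be an invariant measure whose atoms have total mass at most~$\eps$.
There are a $1$-form $\zeta$ with integrable coefficients and a continuous
function $h$ on $M$ such that
\begin{itemize}
\item[(i)] in the interior of any flow box, $\zeta-b-\rmd F$ is smooth for some
tame~$F$; in particular, $\rmd\zeta-\omega_\nu$ is smooth;
\item[(ii)] $|\zeta(R)-h|\leq C\eps$;
\item[(iii)] $\Lambda(\zeta,\,\cdot\,)\leq C\eps$, and
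$\Lambda(\zeta,\,\cdot\,)=0$ outside the atoms.
\end{itemize}
\end{lem}

\begin{proof}
We first compare the forms $b,b'$ of two overlapping flow boxes. Locally, the
transverse coordinates are related by an orientation-preserving diffeomorphism
$z'=g(z)$. For a real-linear map $A$ of $\mathbb{C}$ with positive determinant,
$v\mapsto Av/v$ has winding number zero on the unit circle. So for $z\neq w$ in a
small disc $D_0$, the quotient $(g(z)-g(w))/(z-w)$ has a bounded continuous
argument. The part of $m$ in $D_0$ contributes to $b'-b$ the differential of
\[ \frac1{2\pi}\int_{D_0\setminus\{z\}}
\arg\frac{g(z)-g(w)}{z-w}\,\rmd m(w). \]
This function is continuous wherever $m(\{z\})=0$. The remaining mass contributes
a smooth closed form over $\Int D_0$. Thus $b'-b$ is locally the differential of
a flow-invariant tame function, bounded by a constant times $\nu(M)$.

Cover $M$ by finitely many small convex balls $U_i$, each relatively compact in
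the interior of a flow box with form~$b_i$. Let $\chi_i$ be a subordinate
partition of unity. On $U_i\cap U_j$ write $b_i-b_j=\rmd F_{ij}$, with $F_{ij}$ of
mean zero. Then $F_{ij}$ is tame, linear in~$\nu$, and bounded by $C\nu(M)$. Set
\[ \zeta:=\sum_i\chi_ib_i+\sum_{i,j}\chi_jF_{ij}\,\rmd\chi_i. \]
The functions $F_{ij}+F_{jk}+F_{ki}$ are constant, and $\sum_i\rmd\chi_i=0$.
Hence $\zeta-b_k-\rmd\bigl(\sum_i\chi_iF_{ik}\bigr)$ is smooth on~$U_k$. This
proves (i) locally. On a whole flow box, subtract from $\zeta-b$ a smooth form
with the same differential. A primitive of the difference agrees locally with a
tame function up to a smooth one, so it is tame.

The second sum in $\zeta$ is bounded, which gives~(iii). Finally,
$\zeta(R)=\sum\chi_jF_{ij}\,\rmd\chi_i(R)$ is linear in~$\nu$. The atoms
contribute at most $C\eps$, and the rest of $\nu$ contributes a continuous
function~$h$.
\end{proof}

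Now let $\mu_0,\mu_1$ be as in Proposition~\ref{prop:inflate}, and let $\eps>0$.
Choose a finite union $L$ of periodic orbits such that
\[ \mu_j=\nu_j+\sum_{\gamma\subset L}m_{j\gamma}\gamma,\qquad j=0,1, \]
where $\nu_j(L)=0$ and the atoms of $\nu_j$ have total mass at most~$\eps$. Let
$\zeta_j,h_j$ be given by Lemma~\ref{lem:primitive} for~$\nu_j$.

For $\gamma\subset L$ choose $\vartheta_\gamma$ cohomologous to
$\vartheta^0_\gamma$, with $\vartheta_\gamma(\partial_\theta)>0$, such that
$m_{j\gamma}|\vartheta_\gamma(R)|\leq\eps$ for $j=0,1$ on a thin tube
around~$\gamma$. Take these tubes disjoint. Let $\chi_\gamma(r)\in[0,1]$ be
supported in the tube and equal to $1$ near~$\gamma$, and put
\[ \Theta_j:=\sum_{\gamma\subset L}m_{j\gamma}\chi_\gamma\vartheta_\gamma. \]
The current $\rmd(\zeta_j+\Theta_j)-\omega_{\mu_j}$ is a smooth form, and it is
exact because $[\mu_j]=0$. By adding a smooth form to~$\zeta_j$, and its value on
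$R$ to~$h_j$, we arrange that
\begin{equation}
\label{eqn:primitive}
\rmd(\zeta_j+\Theta_j)=\omega_{\mu_j}.
\end{equation}
Pairing this with $\alpha$ yields
\begin{equation}
\label{eqn:mean}
\int_Mh_j\,\Omega=\mu_j(M)+O(\eps).
\end{equation}

\begin{lem}
\label{lem:reciprocity}
If $\eta$ is any polar form, with residue $a$, then
\[ \Bigl|\langle\eta,\mu_j\rangle-\int_ah_j\alpha\Bigr|\leq C\eps|a|. \]
\end{lem}

\begin{proof}
Up to an exact form, $\eta=w_\gamma\vartheta^0_\gamma+c_\gamma\,\rmd\tau$ near
each of its poles~$\gamma$, and $c_\gamma$ is the mean of $\eta(R)$ on the
boundary torus. Let $\chi$ be a fixed non-decreasing function, equal to $0$
near~$0$ and to $1$ on $[1,\infty)$. Replacing $\vartheta^0_\gamma$ by
$\chi(r/r_1)\vartheta^0_\gamma$ gives a smooth form $\hat\eta$ on~$M$. By
dominated convergence, $\int\hat\eta(R)\,\rmd\mu_j\to\langle\eta,\mu_j\rangle$ as
$r_1\to0$. By \eqref{eqn:cap} and \eqref{eqn:primitive},
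\[ \int\hat\eta(R)\,\rmd\mu_j=\int(\zeta_j+\Theta_j)\wedge\rmd\hat\eta
=\sum_\gamma w_\gamma\int(\zeta_j+\Theta_j)(W)\,\rho\,\Omega. \]
In the term for~$\gamma$ we have $W=W_{\vartheta^0_\gamma}$, and $\rho$ is
supported in the tube $\{r\leq r_1\}$. For small $r_1$ we have
$0\leq\rho\leq Cr_1^{-2}$ and $|W-R|\leq Cr_1$ on this tube, and $\rho\,\Omega$
converges weakly to~$\gamma$.

By Lemma~\ref{lem:primitive}(iii), the tube has $|\zeta_j|$-mass at most
$C\eps r_1T_\gamma$ for small~$r_1$. So replacing $\zeta_j(W)$ by $\zeta_j(R)$,
and then by~$h_j$, changes the integral by at most $C\eps T_\gamma$. If
$\gamma\not\subset L$, the integral involving $\Theta_j$ tends to
$\int_\gamma\Theta_j$, which is at most $\eps T_\gamma$ in absolute value. If
$\gamma\subset L$, it is a multiple of
$\int_{T^2}\vartheta_\gamma\wedge\vartheta^0_\gamma=0$.
\end{proof}

\subsection{Smooth comparison forms}
The Weyl law will be applied only to the two fixed forms provided by the next
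lemma.

\begin{lem}
\label{lem:sigma}
After changing $\zeta_j$ by an exact form with measure coefficients, supported
away from~$L$, we still have $|\zeta_j(R)-h_j|\leq C\eps$ and
$\Lambda(\zeta_j,\,\cdot\,)\leq C\eps$, and there are smooth $1$-forms
$\sigma_0,\sigma_1$ such that
\begin{itemize}
\item[(i)] $\sigma_0(R)\geq h_0$, $\sigma_1(R)\leq h_1$, and
$\int|\sigma_j(R)-h_j|\,\Omega\leq\eps$;
\item[(ii)] $\curl\sigma_j$ is a constant multiple of $R$ near~$L$;
\item[(iii)] $\zeta_j(\curl\sigma_j)$ is a bounded function.
\end{itemize}
\end{lem}

\begin{proof}
We treat $j=1$ and drop the index; for $j=0$, use maxima in place of minima. By
Vitali's covering theorem there are finitely many disjoint small flow boxes
$Q=I\times D$ in $M\setminus L$ that fill as much of the volume as we please.
Write $z=r\rme^{\mathrm{i}\theta}$ on~$D$, and set
\[ \sigma:=(\min h)\,\alpha+\sum_Q\bigl(\min_Qh-\min h\bigr)\,
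k_1(\tau)k_2(r)\,\rmd\tau. \]
Here $k_1,k_2$ take values in $[0,1]$, have compact support in $\Int I$ and
$\Int D$, and equal $1$ on most of $I$ and~$D$. Then (i) and (ii) can be
achieved. The differential of the summand for $Q$ is a multiple of
$k_1k_2'\,\rmd r\wedge\rmd\tau$. So for~(iii) we need $\zeta(\partial_\theta)$ to
be bounded near the support of $k_1k_2'$.

Fix~$k_1$, and a cut-off function $l_1(\tau)$ with compact support in $\Int I$
that equals $1$ near the support of~$k_1$. Choose a circle $\{r=r_0\}$ close to
$\partial D$ with $m$-measure zero, and a thin open round annulus $A$ around it.
For $z,w\in A$ put
\[ G_w(z):=\frac1{2\pi}\begin{cases}\arg(1-w/z)&\text{if }|z|>|w|,\\
\arg(1-z/w)&\text{if }|z|<|w|,\end{cases} \]
using the principal branch, and set $G:=\int_AG_w\,\rmd m(w)$. Then
$|G_w|\leq1/4$. The form $b_w-\rmd G_w$ is the sum of
$\mathbf{1}_{\{r>|w|\}}\,\rmd\theta/2\pi$ and a bounded jump term along
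$\{r=|w|\}$, which is proportional to~$\rmd r$. Hence
$(b-\rmd G)(\partial_\theta)$ is locally bounded on~$A$. Moreover, $|G|$ and
$\Lambda(\rmd G,\,\cdot\,)$ are at most $m(A)$ times a constant independent
of~$A$.

Let $F$ be the tame function from Lemma~\ref{lem:primitive}(i). No atom meets the
cylinder $\{r=r_0\}$, so $F$ and $\partial_\tau F$ are continuous at its points.
Choose a smooth function $\tilde F(\tau,\theta)$ such that $F-\tilde F$ and its
$\tau$-derivative are small on this cylinder, over the support of~$l_1$. Put
$H:=F-\tilde F+G$. If the approximation is good enough and $A$ is thin enough,
then $H$, $\partial_\tau H$ and $\Lambda(\rmd H,\,\cdot\,)$ are as small as we
like on $\operatorname{supp}(l_1)\times A$.

Let $l_2(r)\in[0,1]$ have compact support in~$A$ and equal $1$ near~$r_0$. Replace
$\zeta$ by $\zeta-\rmd(l_1l_2H)$. This changes $\zeta(R)$ and
$\Lambda(\zeta,\,\cdot\,)$ by less than~$\eps$, since $l_2'$ enters neither. In
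the interior of $\{l_1l_2=1\}$, the new form equals $b-\rmd G$ up to a smooth
form. It remains to choose $k_2$ with $k_2'$ supported close enough to~$r_0$.
\end{proof}

\subsection{Smoothing}
From now on, $C'$ and the constants in $O'(\,\cdot\,)$ may depend on $\eps$ and on
all choices made so far. They do not depend on the parameters $\delta,t,k$ below.

\begin{lem}
\label{lem:smooth}
For small $\delta>0$ there are smooth $1$-forms $\beta_0,\beta_1$, depending
on~$\delta$, with the following properties. Call a tangent vector $v$
\emph{good} if
\[ |v-R|\leq C'\delta\qquad\text{and}\qquad|\beta_i(v)-h_i|\leq C\eps
\quad\text{for }i=0,1. \]
Then
\begin{itemize}
\item[(i)] $R$ is good, and $|\beta_j|\leq C\eps/\delta$;
\item[(ii)] at every point, $\curl\beta_j$ is the sum of a non-negative multiple
of a good vector and a vector of length at most $C'\delta$;
\item[(iii)] $|\beta_j(\curl\sigma_j)|\leq C'$.
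\end{itemize}
\end{lem}

\begin{proof}
Fix a frame $E_1,E_2,E_3$ of~$TM$ and a smooth probability density $\varkappa$
supported in the unit ball of~$\R^3$. Let $\Phi_y$ be the time-one map of
$\sum y_iE_i$. For a form $\zeta$ with measure coefficients, set
\[ \zeta^\delta:=\int_{\R^3}\Phi_{\delta y}^*\zeta\;\varkappa(y)\,\rmd y. \]
For small $\delta$ the maps $y\mapsto\Phi_{\delta y}(x)$ embed the unit ball.
Hence $\zeta^\delta$ is smooth, and
$|\zeta^\delta(x)|\leq C\delta^{-3}|\zeta|(B_{C\delta}(x))$. The operation commutes
with~$\rmd$.

It follows that $\delta|\zeta_j^\delta|\leq C\eps$ for small~$\delta$. Since
$\Lambda(\zeta_j,\,\cdot\,)=0$ on~$L$, we also have $\delta|\zeta_j^\delta|\to0$
uniformly on tubes of radius $C'\delta$ around~$L$. The map $\Phi_{\delta y}$
changes $R$ by $O(\delta)$ and $\curl\sigma_j$ by $O'(\delta)$. So
Lemma~\ref{lem:sigma} and the continuity of $h_j$ give
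\[ \zeta_j^\delta(R)=h_j+O(\eps),\qquad\zeta_j^\delta(\curl\sigma_j)=O'(1). \]
Since $\nu_j\geq0$, the vector field dual to $\omega_{\nu_j}^\delta$ is at each
point a non-negative multiple of an average of vectors $\Phi_{\delta y}^*R$. Such
an average is within $C\delta$ of~$R$.

Let $\chi$ be non-decreasing, equal to $0$ on $[0,1]$ and to $1$ on $[2,\infty)$.
With $r$ the distance from~$L$, set
\[ \beta_j:=\zeta_j^\delta+\chi(r/K\delta)\,\Theta_j. \]
As $|\Theta_j|\leq C'/r$, we can fix $K$ so large that the second summand has
length at most $\eps/\delta$. This gives~(i), and it shows that vectors within
$O(\delta)$ of $R$ are good. Statement (iii) follows with the help of
Lemma~\ref{lem:sigma}(ii).

Put $\omega_j:=\rmd\zeta_j-\omega_{\nu_j}$. This form is smooth, and it equals
$-\rmd\Theta_j$ outside~$L$ by~\eqref{eqn:primitive}. Hence
\[ \rmd\beta_j=\omega_{\nu_j}^\delta+\rmd\bigl(\chi(r/K\delta)\bigr)\wedge\Theta_j
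+(\omega_j^\delta-\omega_j). \]
The first term is dual to a non-negative multiple of a good vector, and the last
is $O'(\delta)$. By~\eqref{eqn:cap}, the middle term is dual to a non-negative
multiple of $W=W_{\vartheta_\gamma}$, supported in $\{r\leq2K\delta\}$. There $W$
is good: we have $|W-R|\leq C'\delta$, $\Theta_i(W)=0$, and
$\zeta_i^\delta(W-R)\to0$ as $\delta\to0$. The good vectors at a point form a
convex set, so (ii) follows.
\end{proof}

\subsection{Applying the Weyl law}

\begin{proof}[Proof of Proposition~\ref{prop:inflate}]
Replace $\sigma_0$ by $\sigma_0+C_1\eps\alpha$ and $\sigma_1$ by
$\sigma_1-C_1\eps\alpha$, with $C_1$ to be specified. This does not affect
Lemma~\ref{lem:smooth}(iii). For small $t>0$ consider the three triangles with
vertices
\[ \alpha,\ \alpha+t\sigma_j,\ \alpha+t\beta_j\quad(j=0,1)\qquad\text{and}\qquad
\alpha,\ \alpha+t\beta_0,\ \alpha+t\beta_1. \]
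By Lemma~\ref{lem:smooth}, a form $\lambda$ in any of them satisfies
\[ \curl\lambda=Jv+tY \]
at each point, where $J\geq1$, the vector $v$ is good, $|Y|\leq C'$, and
$|\beta_j(Y)|\leq C'$ for those $\beta_j$ that occur in the triangle. In the third
triangle we even have $|Y|\leq C'\delta$. Therefore
\[ \lambda(\curl\lambda)=J\bigl(1+O'(t+\delta)\bigr). \]
So for all sufficiently small $t$ and $\delta$ the triangles consist of contact
forms. For the $\beta_j$ and $\sigma_j$ that occur we have
\begin{equation}
\label{eqn:values}
\beta_j(R_\lambda)=h_j+O(\eps),\qquad\sigma_j(R_\lambda)=\sigma_j(R)+O(\eps),
\qquad\alpha(R_\lambda)=1+O'(t+\delta).
\end{equation}
By \eqref{eqn:gray} and~(S2), we may also assume that
$c_k(\lambda)\leq2c_k(\alpha)$.

The constants in $O(\eps)$ do not depend on~$C_1$, so we can take $C_1$ larger
than their sum. Then $(\sigma_0-\beta_0)(R_\lambda)>0$ on the first triangle, and
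$(\beta_1-\sigma_1)(R_\lambda)>0$ on the second. Again by \eqref{eqn:gray}
and~(S2),
\begin{equation}
\label{eqn:sandwich}
c_k(\alpha+t\beta_1)-c_k(\alpha+t\beta_0)\geq
c_k(\alpha+t\sigma_1)-c_k(\alpha+t\sigma_0).
\end{equation}
The right-hand side is independent of~$\delta$. By \eqref{eqn:mean} and
Lemma~\ref{lem:sigma}(i),
\[ \vol(\alpha+t\sigma_j)=\vol(\alpha)+2t\bigl(\mu_j(M)+O(\eps)\bigr)+O'(t^2). \]
Set $\Delta:=(\mu_1(M)-\mu_0(M))/\vol(\alpha)>0$ and fix a small~$t$. By~(S3), the
right-hand side of \eqref{eqn:sandwich} is at least $t(\Delta-C\eps)c_k(\alpha)$
for all large~$k$.

Fix such a~$k$ and apply (S4) to the third triangle. In view
of~\eqref{eqn:values}, for each small $\delta$ some form in this triangle has an
orbit set $a$ in the class $\Gamma$ with
\begin{equation}
\label{eqn:ak}
\int_a\alpha\leq3c_k(\alpha),\qquad
\int_a(h_1-h_0)\alpha\geq(\Delta-C\eps)c_k(\alpha).
\end{equation}
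The tangent directions of $a$ are within $C'\delta$ of~$R$. In particular, the
lengths of its components are bounded below, so their number is bounded. By the
Arzel\`a--Ascoli theorem, a subsequence converges as $\delta\to0$ to an orbit set
$a_k$ of~$\alpha$. It lies in the class~$\Gamma$, and it satisfies \eqref{eqn:ak}
because the $h_j$ are continuous.

Let $\eta_k$ be a polar form with residue $a_k+a_*$. By
Lemma~\ref{lem:reciprocity},
\[ \langle\eta_k,\mu_1-\mu_0\rangle\geq(\Delta-C\eps)c_k(\alpha)-C'. \]
If $\eps$ was chosen with $C\eps<\Delta$, this is positive for large~$k$.
\end{proof}

\section{The return map of a flow of zero entropy}
\label{section:surface}
From now on we assume that $\htop(\alpha)=0$. In this section we prove
Theorem~\ref{thm:integral} and the following proposition, which will take care of
the homological hypotheses in Proposition~\ref{prop:inflate}.

\begin{prop}
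\label{prop:cone}
For every signed invariant measure $\mu$ there is a Reeb cycle with non-negative
coefficients in the class~$[\mu]$.
\end{prop}

There are always at least two periodic orbits~\cite{cghu}. If there are exactly
two, then $M$ is a sphere or a lens space~\cite{chhl}, and both statements are
trivial. So in this section we assume that there are at least three.

\subsection{Reduction to a surface map}
\label{subsection:reduction}

\begin{lem}
\label{lem:section}
There is a polar form $\eta$ with $\eta(R)>0$.
\end{lem}

\begin{proof}
Otherwise, by Lemma~\ref{lem:average}, the space of functions
$\langle\eta,\,\cdot\,\rangle$ misses the open cone of positive functions in
$C^0(\calM)$. By the Hahn--Banach theorem it is annihilated by a probability
measure on~$\calM$. The barycentre $\mu_1\in\calM$ of this measure satisfies
$\langle\eta,\mu_1\rangle=0$ for all~$\eta$. Taking $L=\emptyset$ shows that
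$[\mu_1]=0$. This contradicts Proposition~\ref{prop:inflate}, with $\mu_0=0$ and
with $-a_*$ an orbit set from~(S1).
\end{proof}

We take $\eta=\rmd p$ as in Section~\ref{subsection:section}. The link $L$ may be
enlarged at will, and we let it have at least three components. Then the fibre
$S$ carries a hyperbolic metric with geodesic boundary. Some power $g=\psi^n$ of
the return map preserves each boundary circle and is isotopic to a product,
possibly empty, of non-zero powers of Dehn twists along disjoint closed geodesics
in $\Int S$. Isotopies may move the boundary. Let $\mathcal{C}$ consist of these
geodesics and the components of~$\partial S$.

The lifts of the curves in $\mathcal{C}$ cut the universal cover $\tilde S$ into
\emph{regions}. For each region $P$ there is a lift $g_P$ of $g$ that commutes
with the stabiliser $G_P$ of $P$ in the deck group. It corresponds to the lift of
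the product of Dehn twists that is the identity in the middle of~$P$.

Let $\tilde c\subset\partial P$ be a lift of $c\in\mathcal{C}$, and let $T$
generate its stabiliser. Adding ideal points turns $\tilde S/T$ into a compact
annulus~$A_c$, on which $g_P$ induces a homeomorphism~$g_c$. We measure rotation
numbers with the lift~$g_P$. The boundary circle of $A_c$ on the side of $P$ has
rotation number~$0$, since $g_P$ fixes the limit set of~$G_P$. If $c$ is interior
and $P'$ is the region across~$\tilde c$, then $g_P=T^\ell g_{P'}$ with
$\ell\neq0$, and the other boundary circle has rotation number~$\ell$. If
$c\subset\partial S$, the other boundary circle is $c$ itself. Let $I_c$ be the
closed interval between the two boundary rotation numbers. We call $c$
\textbf{twisted} if $I_c$ is not a point.

\subsection{Invariant annuli}
We quote two results of Le Calvez and Tal \cite[Theorems A and~B]{lcta}. They
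apply to a homeomorphism of the open annulus, isotopic to the identity, that has
zero entropy on every compact invariant set. A point is \emph{escaping} if its
forward orbit tends to an end. We regard the two ends as fixed points on a
sphere. Write $x\leadsto y$ if every neighbourhood of $x$ has a positive iterate
that meets any given neighbourhood of~$y$.
\begin{itemize}
\item[(LT1)] Every non-escaping point has a rotation number, and this number is
continuous on the set of non-escaping, non-wandering points.
\item[(LT2)] Non-escaping points on a common cycle
$x_1\leadsto\dots\leadsto x_k\leadsto x_1$, which may pass through the ends, have
the same rotation number.
\end{itemize}

\begin{lem}
\label{lem:annuli}
Let $c\in\mathcal{C}$ be twisted.
\begin{itemize}
\item[(a)] Every rational number in $\Int I_c$ is the rotation number of a
periodic point of~$g_c$.
\item[(b)] There are an interval $[\rho-e,\rho+e]\subset\Int I_c$ and a connected
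open $g_c$-invariant set $X_c$, relatively compact in $\Int A_c$ and containing an
essential loop, with the following property. The rotation number is continuous on
$\overline X_c$, with $|\rot-\rho|<e$ on $X_c$ and $|\rot-\rho|=e$ on its
frontier.
\end{itemize}
\end{lem}

\begin{proof}
The map $g_c$ preserves the lift of $\rmd\alpha$ to $\Int A_c$, and
$g_c^*\alpha-\alpha$ is exact. So the flux of $g_c$ through essential loops
vanishes, and every essential simple loop in $\Int A_c$ meets its image. Now (a)
is the Poincar\'e--Birkhoff theorem in the form of \cite[Theorem~2.1]{glp}.

An ergodic measure of $g_c$ either lives on $\partial A_c$ or is a
countable-to-one extension of an invariant measure of~$g$. Hence $g_c$ has zero
entropy. Attach open collars to $A_c$, extend $g_c$ as a product, and
apply~(LT1). We see that $\rot$ is defined on all of $A_c$ and is continuous on
the non-wandering set.

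Let $X\subset\Int A_c$ be the open invariant set of points having a neighbourhood
whose full orbit is relatively compact in $\Int A_c$. By Poincar\'e recurrence,
recurrent points are dense in~$X$. We claim that every $x\in\Int A_c\setminus X$
lies on a cycle through an end of $\Int A_c$.

Suppose that the forward orbit $U^+$ of an open set is relatively compact. Then
$g_c(U^+)$ has full measure in~$U^+$, so the closure of $U^+$ is invariant. The
same holds for backward orbits. Thus there are ends $\infty_\pm$ with
$\infty_-\leadsto x\leadsto\infty_+$. The claim follows if
$\infty_+\leadsto\infty_-$, in particular if the two coincide. Otherwise, the
forward orbit $U^+$ of any small open neighbourhood of $\infty_+$ stays away
from~$\infty_-$. The area of $U^+\setminus g_c(U^+)$ is then the flux, which is
zero. So again the closure of $U^+$ is invariant. It contains~$x$, because
$x\leadsto\infty_+$. This shows that $\infty_+\leadsto x$ and proves the claim.

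By~(LT2), the non-escaping points of $\Int A_c\setminus X$ have at most two
rotation numbers. Escaping points have the rotation number of a boundary circle.
So $\rot$ takes at most four values outside~$X$. Choose
$[\rho-e,\rho+e]\subset\Int I_c$ avoiding these values, with $\rho$ the rotation
number of a periodic point~$z$. Let $X_c$ be the component containing $z$ of the
open set $\{x\in X\co|\rot(x)-\rho|<e\}$. Its closure in $A_c$ consists of
non-wandering points. By continuity of~$\rot$, this closure lies in~$X$, and
$|\rot-\rho|=e$ on the frontier of~$X_c$.

The set $X_c$ is invariant under a power of~$g_c$. If it contained no essential
loop, it would lift homeomorphically to~$\tilde S$, and all its recurrent points
would have the same rotation number as~$z$. By density, $\rot$ would be constant
on $\overline X_c$, which it is not. So $X_c$ contains an essential simple loop.
This loop meets its image, whence $g_c(X_c)=X_c$.
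\end{proof}

\subsection{The pieces between the annuli}
For an interior curve $c\in\mathcal{C}$, the two boundary circles of $A_c$ lie in
different components of $A_c\setminus\overline X_c$, which we call the two
\emph{sides}. They are half-open annuli, since $\overline X_c$ is connected. The
complement $K_c$ of the two sides is a compact invariant subset of $\Int A_c$.

Lifting, we associate with every lift $\tilde c$ two sides in~$\tilde S$. Outside
a uniformly bounded neighbourhood of~$\tilde c$ they agree with the components of
$\tilde S\setminus\tilde c$. For a region~$P$, let $\tilde U_P$ be the set of
points of $\Int\tilde S$ that lie on the side of $P$ for every interior lift
$\tilde c\subset\partial P$. This set is open and invariant under $g_P$
and~$G_P$, and it lies within bounded distance of~$P$.

\begin{lem}
\label{lem:pieces}
\textup{(a)} Every point of $\Int S$ lies in the image of some $K_c$ or of
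some~$\tilde U_P$.

\textup{(b)} For a suitable subgroup $G'\subset G_P$ of finite index,
$\tilde U_P/G'$ is the complement of a finite set in a closed surface $\Sigma$ of
genus at least~$2$. The loops around the punctures correspond to multiples of
curves in~$\mathcal{C}$. The homeomorphism of $\Sigma$ induced by $g_P$ is
isotopic to the identity relative to the punctures, and it preserves a finite
measure of full support with rotation vector zero.
\end{lem}

\begin{proof}
(a) Let $x\in\Int\tilde S$ project to a point outside the images of the~$K_c$.
Start in any region. Whenever $x$ lies on the far side for some boundary geodesic
of the current region, cross that geodesic. This walk never turns back. It
terminates, since $x$ lies on the near side for all sufficiently distant
geodesics. It ends in a region $P$ with $x\in\tilde U_P$.

(b) For an interior lift $\tilde c\subset\partial P$, let $Z_{\tilde c}$ be the
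closed complement of the side of~$P$. These sets are pairwise disjoint. Indeed,
the intersection of two of them is compact and $g_P$-invariant. If it were
non-empty, it would contain a frontier point of one of the two sets. Such a point
lies over some $\overline X_c$, so it has non-zero rotation number for~$g_P$, and
its orbit is unbounded. This is a contradiction.

Thus $\tilde U_P/G_P$ is obtained from $\Int\tilde S/G_P$ by removing disjoint
closed neighbourhoods of some of the ends. Since the sides are half-open annuli,
it is a surface of finite type, and the inclusion is a homotopy equivalence. Its
Euler characteristic is negative, so it has a finite cover $\tilde U_P/G'$ of
genus at least~$2$. The induced map preserves the orientation and has a lift that
commutes with~$G'$. It is therefore isotopic to the identity. The area form
$\rmd\alpha$ defines an invariant measure of full support, which is finite
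because $\tilde U_P/G'$ is relatively compact in $\tilde S/G'$. The area swept out
by a loop during the isotopy is the integral of the exact form $g^*\alpha-\alpha$
over that loop. So the rotation vector vanishes.
\end{proof}

To homeomorphisms as in (b) we can apply a theorem of Guih\'eneuf, Le Calvez and
Passeggi \cite[Theorem~A]{glp}:
\begin{itemize}
\item[(GLP)] The rotation vector of every ergodic measure is a limit of rotation
vectors of periodic orbits. Unless the map is the identity, it has periodic
points of arbitrarily large minimal period.
\end{itemize}

\subsection{A continuous integral}
\label{subsection:integral}

\begin{proof}[Proof of Theorem~\ref{thm:integral}]
It suffices to find a continuous $g$-invariant function $f_0\geq0$, not
identically zero, with compact support in $\Int S$. For then
$\max_{0\leq i<n}f_0\circ\psi^i$ is $\psi$-invariant, and it extends along flow
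lines to a continuous function on $M$ that vanishes near~$L$.

If some $c\in\mathcal{C}$ is twisted, take the function $e-|\rot-\rho|$ on~$X_c$,
extended by zero. Let $f_0$ be its maximum over the fibres of the covering
$\Int A_c\to\Int S$. If $g$ is the identity, any $f_0$ will do.

In the remaining case $g$ is isotopic, but not equal, to the identity, and there
is only one region. By~(GLP), $g$ has a periodic point in $\Int S$ that is not
fixed. Add its Reeb orbit to~$L$. On the new fibre, $g$ defines a non-trivial
mapping class, which becomes trivial when the new holes are filled. By the Birman
exact sequence it lies in a braid group of~$S$, and these groups are
torsion-free; see~\cite{fama}. So the new return map has infinite order up to
isotopy. The new collection $\mathcal{C}$ therefore contains an interior curve,
and interior curves are twisted.
\end{proof}

\subsection{The cone of periodic orbits}

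\begin{proof}[Proof of Proposition~\ref{prop:cone}]
Let $\kappa$ be a closed $1$-form on $M$ with $\int_\gamma\kappa\geq0$ for all
periodic orbits~$\gamma$. We show that $\int\kappa(R)\,\rmd\mu=0$ for all
$\mu\in\calM$. By duality, the convex cone generated by the periodic orbits is
then dense in the linear span of the classes~$[\mu]$. A dense convex subset of a
finite-dimensional vector space is the whole space, so the proposition follows.

For $x\in S$, let $D(x)$ be the integral of $\kappa$ along the flow line from $x$
to its $n$-th return~$g(x)$. Then $\rmd D=g^*\kappa-\kappa$. With $\varphi$ a
primitive of $\kappa$ on~$\tilde S$, we get
\begin{equation}
\label{eqn:drift}
D=\varphi\circ g_P-\varphi+d_P,
\end{equation}
where the constant $d_P$ depends only on the image of $P$ in~$S$. Along an orbit
of $g_c$ that is relatively compact in $\tilde S/T$ and has rotation number~$\rho$,
the mean of $D$ is
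\[ d_c(\rho):=d_P+\rho\int_c\kappa. \]
At one end of $I_c$ this equals~$d_P$. At the other end it equals $d_{P'}$ if $c$
is interior, and the mean of $D$ on~$c$ if $c\subset\partial S$.

\vspace{1mm}

Step 1: \emph{$\kappa$ has integral zero over all periodic orbits.}
Suppose not. By (S1) and~(S3), there are orbit sets in the class $\Gamma$ of
arbitrarily large action. So the ratio
$\int_\gamma\kappa/\langle\eta,\gamma\rangle$ has infimum zero, and it takes two
different values. Include two such orbits in~$L$. The means of $D$ on the
corresponding boundary circles of $S$ are then different. As $S$ is connected,
$d_c$ is non-constant on $I_c$ for some~$c$. By Lemma~\ref{lem:annuli}(a) we have
$d_c\geq0$ on~$I_c$, and hence $d_c>0$ on $\Int I_c$.

Let $U\subset M$ be the open invariant set swept out by the image of~$X_c$. Every
orbit in $\overline U$ has positive mean of $\kappa(R)$. After averaging $\kappa$
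over a long time, we have $\kappa(R)>0$ on~$\overline U$. Choose a function
$v\geq0$, not identically zero, with compact support in~$U$. If $v$ is
$C^1$-small, the Reeb vector fields of the forms $(1+sv)\alpha$, $s\in[0,1]$, have
$\kappa$-value at least some $\kappa_0>0$ on~$\overline U$. Their flows
preserve~$U$ and agree with that of $\alpha$ outside~$U$. So in each of their
orbit sets in the class~$\Gamma$, the orbits in $U$ have total action at most
$[\kappa](\Gamma)/\kappa_0$. By~(S4), the differences
$c_k((1+v)\alpha)-c_k(\alpha)$ are bounded above. This contradicts~(S3), since
$\vol((1+v)\alpha)>\vol(\alpha)$.

\vspace{1mm}

Step 2: \emph{$\kappa$ vanishes on all invariant measures.}
By Step~1 and Lemma~\ref{lem:annuli}(a), we have $d_c\equiv0$ for twisted~$c$. If
$c\subset\partial S$, then $c$ is homologous in $M$ to a multiple of a periodic
orbit, and the mean of $D$ on $c$ is zero. It follows that $\int_c\kappa=0$ for
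all $c\in\mathcal{C}$, and $d_P=0$ for all~$P$.

It suffices to show that $\int D\,\rmd m=0$ for every ergodic measure $m$ of $g$
on $\Int S$. By Lemma~\ref{lem:pieces}(a), $m$ is carried by the image of some
$K_c$ or of some~$\tilde U_P$. In the first case, $\varphi$ descends to a bounded
function on~$K_c$. By~\eqref{eqn:drift} the Birkhoff sums of $D$ are bounded
there, and we are done.

In the second case, pull $m$ back to $\tilde S/G'$ and restrict it to
$\tilde U_P/G'\subset\Sigma$. This gives a finite, non-zero invariant measure,
whose projection is a multiple of $m$ by ergodicity. The class of $\kappa$
vanishes on the loops around the punctures, so it extends over~$\Sigma$.
By~\eqref{eqn:drift}, its value on the rotation vector of an invariant measure on
$\tilde U_P/G'$ is the integral of~$D$. This value is zero for periodic orbits,
by Step~1, and the punctures have rotation vector zero. By (GLP) and ergodic
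decomposition, it is zero for all invariant measures.
\end{proof}

\section{Existence of calibrations}
\label{section:existence}
We can now put the pieces together.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Consider the convex cone in $C^0(\calM)$ of the functions
$\langle\eta,\,\cdot\,\rangle$, where $\eta$ is a polar form with non-negative
weights. We claim that the constant function $1$ lies in its closure.

If not, the Hahn--Banach theorem gives a signed measure on $\calM$ of positive
total mass that is non-positive on the cone. The barycentres of its positive and
negative parts are invariant measures $\mu_1,\mu_0$ with $\mu_1(M)>\mu_0(M)$ and
\begin{equation}
\label{eqn:separate}
\langle\eta,\mu_1-\mu_0\rangle\leq0\qquad\text{whenever $\eta$ has non-negative
weights.}
\end{equation}
This applies to $\pm\kappa$ for every closed $1$-form $\kappa$ on~$M$, so
$[\mu_1]=[\mu_0]$. By Proposition~\ref{prop:cone}, we can add the same
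non-negative Reeb cycle to $\mu_0$ and $\mu_1$ so that both classes become zero.
By (S1) and the same proposition, there is a non-negative Reeb cycle $a_*$ in the
class~$-\Gamma$. Proposition~\ref{prop:inflate} now yields a polar form with
non-negative weights that violates~\eqref{eqn:separate}. This proves the claim.

Thus, for $0<\eps<1/4$ there is a polar form $\eta$ with non-negative weights and
$|\langle\eta,\mu\rangle-1|<\eps$ for all $\mu\in\calM$. Its cohomology class
extends over the orbits of weight zero, so we may assume that all weights are
positive. By Lemma~\ref{lem:average}, $\eta$ is cohomologous to an
$\eps$-calibration. Proposition~\ref{prop:model} then gives a Bott-integrable form
$\rme^u\alpha$ with $|u|<2\eps$.
\end{proof}

\end{document}
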